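\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\FN}{F_N}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Mc}{\mathrm{Mc}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\CVN}{\mathrm{CV}_N}
\newcommand{\FF}{\mathcal{FF}_N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{facts}[thm]{Facts}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolic extensions of free groups]{A characterization of the hyperbolic extensions of free groups}
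\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finitely generated subgroup $\Gamma$ of $\Out(\FN)$ it is shown that the associated extension of $\FN$ is word-hyperbolic if and only if all non-trivial conjugacy classes grow under $\Gamma$ at least at some common exponential rate. If the elements of infinite order in $\Gamma$ are atoroidal and fully irreducible, we show that hyperbolicity of the extension is equivalent to convex cocompactness of $\Gamma$, and also to $\Gamma$ being undistorted in Outer space. This gives a converse to a theorem of Dowdall and Taylor. The proof carries Kapovich and Lustig's analysis of diagonal leaves over from the powers of one automorphism to the geodesics of $\Gamma$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Every subgroup $\Gamma$ of the mapping class group of a closed hyperbolic surface $\Sigma$ determines an extension of $\pi_1\Sigma$ by $\Gamma$, and one knows exactly when this extension is word-hyperbolic. By work of Farb--Mosher \cite{FM} and Hamenst\"adt \cite{Ham} this happens if and only if $\Gamma$ is convex cocompact, or equivalently \cite{Ham,KeL}, if $\Gamma$ is finitely generated and quasi-isometrically embedded in the curve graph. Bestvina--Bromberg--Kent--Leininger \cite{BBKL} added that it is enough for $\Gamma$ to be purely pseudo-Anosov and undistorted.

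\smallskip

For a free group $\FN$ of rank $N\geq 2$, a subgroup $\Gamma\leq\Out(\FN)$ determines in the same way an extension
$$1\to \FN\to E_\Gamma\to\Gamma\to 1,$$
where $E_\Gamma$ is the preimage of $\Gamma$ in $\Aut(\FN)$. The problem of describing those $\Gamma$ for which $E_\Gamma$ is hyperbolic goes back to \cite{BF92,Mo,BFH97}. It was solved for cyclic $\Gamma$ by Brinkmann \cite{Br}: an infinite cyclic group qualifies if and only if its generator is {\em atoroidal}, i.e.\ has no non-trivial periodic conjugacy class. Groups generated by high powers of finitely many automorphisms are treated in \cite{BFH97,Uy19,Gh}.

The most general sufficient condition is due to Dowdall--Taylor \cite{DT1}: $E_\Gamma$ is hyperbolic if the elements of infinite order in $\Gamma$ are atoroidal and $\Gamma$ is {\em convex cocompact}, meaning that its orbit map to the free factor graph $\FF$ is a quasi-isometric embedding (see also \cite{HH}). This condition forces all elements of infinite order to be {\em fully irreducible} (or {\em iwip}), and so it is not necessary. Their work leaves two questions. What is the correct condition in general? And are reducible elements the only obstruction to the converse? In \cite{DT2} they obtained a converse under the additional assumption that the elements of proper free factors have uniformly bounded ``width'' in $E_\Gamma$.

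\smallskip

This paper answers both questions. We denote by $\|w\|$ the cyclically reduced length of $w\in\FN$ in a fixed basis, and by $|\gamma|$ the word length in $\Gamma$.

\begin{thm}\label{main1}
Let $\Gamma\leq\Out(\FN)$ be finitely generated. Then $E_\Gamma$ is word-hyperbolic if and only if there is a constant $\lambda>1$ such that every $w\in\FN\smallsetminus\{1\}$ satisfies
$$\|\gamma(w)\|\geq\lambda^{|\gamma|}\quad\text{for all but finitely many }\gamma\in\Gamma .$$
\end{thm}

The group $\Gamma$ is not assumed to be hyperbolic, nor even finitely presented, and no bound is required on the finite exceptional set, which depends on $w$. The last point separates Theorem \ref{main1} from the flaring conditions of the combination theorems \cite{BF92,MS}. Those ask for expansion within a number of steps that is the same for all $w$. Already for cyclic $\Gamma$, obtaining this uniformity is the main difficulty in Brinkmann's theorem.

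\smallskip

In the absence of reducible elements, the picture known for surfaces reappears:

\begin{thm}\label{main2}
Let $\Gamma\leq\Out(\FN)$ be finitely generated, with $N\geq3$, and assume that every element of infinite order in $\Gamma$ is an atoroidal iwip. Then the following are equivalent:
\begin{enumerate}
\item The extension $E_\Gamma$ is word-hyperbolic.
\item The group $\Gamma$ is convex cocompact.
\item The orbit map from $\Gamma$ to Outer space $\CVN$, with the Lipschitz metric, is a quasi-isometric embedding.
\end{enumerate}
\end{thm}

The implication $(2)\Rightarrow(3)$ holds because the projection $\CVN\to\FF$ is coarsely Lipschitz \cite{BF14}, and $(2)\Rightarrow(1)$ is the theorem of \cite{DT1}. We prove $(3)\Rightarrow(1)$ and $(1)\Rightarrow(2)$. As atoroidality is automatic if $E_\Gamma$ is hyperbolic, one obtains:

\begin{cor}
Let $N\geq 3$. If $E_\Gamma$ is word-hyperbolic, then either $\Gamma$ is convex cocompact, or some element of infinite order in $\Gamma$ preserves the conjugacy class of a proper free factor.
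\end{cor}

The method comes from Kapovich--Lustig \cite{KL14}. For one atoroidal iwip they show that the leaves dual to the forward limit tree are exactly the uniformly contracted ones. Their proof has two ingredients. First, a dual leaf keeps losing illegal turns, so that it is built from longer and longer pieces of a minimal lamination. Second, the rays issuing from a remaining singularity are joined by chains of leaves, since otherwise a blow-up of the graph would exhibit a free factor.

Along a geodesic of $\Gamma$ there is no train track map, but both ingredients have versions that do not need one (Propositions \ref{step3} and \ref{step4}). We use them to exclude lines which are stretched slowly in both directions of the geodesic. Periodicity is replaced by recurrence with respect to an invariant measure, in the spirit of \cite{Ho}. What has to be added is a substitute for legal paths: we show that a word which has expanded for long enough expands forever (Proposition \ref{step2}). The overall scheme, in which a closed invariant set of tangencies is shown to carry no invariant measure, is borrowed from Bochi--Gourmelon's theorem on linear cocycles \cite{BG}.

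\bigskip
\noindent
\underline{Organisation of the paper:}
\begin{itemize}
\item In \S\ref{background} we state the known results on laminations, trees and flaring that are used later.
\item In \S\ref{forcing} we introduce ``forcing'', which is our way to keep track of cancellation.
\item In \S\ref{steps12} we show that expansion persists, and we define the two slow laminations of a geodesic in $\Gamma$.
\item In \S\ref{steps34} we prove the two statements on dual leaves and diagonal chains. The group $\Gamma$ plays no role there.
\item In \S\ref{steps57} we show that the two slow laminations are disjoint, and we derive both theorems.
\item In \S\ref{discussion} we comment on the hypotheses and on what remains open.
\end{itemize}

\section{Terminology and background}\label{background}

In this section $H$ is a non-abelian free group of rank at most $N$.

\subsection{Laminations and currents}

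A {\em line} is an ordered pair of distinct points of $\partial H$. A {\em lamination} is a non-empty closed set of lines, called its {\em leaves}, which is invariant under $H$ and under the flip. A finitely generated subgroup {\em carries} a line if both ends lie in the boundary of one of its conjugates. A minimal lamination {\em fills} $H$ if no proper free factor carries one of its leaves.

A {\em current} is an $H$- and flip-invariant Radon measure on the space of lines. Every lamination contains the support of a non-zero current, and the space of projectivized currents is compact. The counting current of $w$ is denoted by $\eta_w$, with $\eta_1=0$. For a very small $H$-tree $T$, the intersection number $\langle T,\nu\rangle$ is continuous in $(T,\nu)$, linear in $\nu$, and equal to $\|w\|_T$ for $\nu=\eta_w$ \cite{KL09}. It vanishes if and only if $\supp(\nu)$ lies in the dual lamination $L^2(T)$ \cite{KL10}, and then $\nu$ is called {\em dual} to $T$.

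\begin{defn}
An element $w\in H$ {\em closes a diagonal chain} in a lamination $\Lambda$ if there are $k\geq1$ and $\xi_0,\dots,\xi_k\in\partial H$ with $\xi_k=w\xi_0$, such that all $(\xi_{p-1},\xi_p)$ are leaves of $\Lambda$.
\end{defn}

Let $\tau$ be a marked graph for $H$ without vertices of valence 1. The {\em Whitehead graph} of $\Lambda$ at a vertex of $\tau$ has the edge germs at that vertex as vertices, and the turns used by $\Lambda$ as edges. We call $\Lambda$ {\em unfoldable} if for every $\tau$ one of these graphs is disconnected or has a cut vertex. The following is a form of Whitehead's lemma.

\begin{lem}\label{whitehead}
Let $\nu\neq0$ be a current. If $\nu(P^c\times P)$ has infimum $0$, where $P$ runs over the non-empty proper clopen subsets of $\partial H$, then $\supp(\nu)$ is unfoldable.
\end{lem}

\begin{proof}
Suppose that all Whitehead graphs in $\tau$ are connected and without cut vertex. Call a direction in $\tilde\tau$ mixed if it contains ends from both $P$ and $P^c$. Since $P$ is clopen, there is an oriented edge $e$ which points in a mixed direction, while none of the edges following $e$ does. The Whitehead graph at the terminal vertex of $e$ stays connected when $\bar e$ is removed. So some used turn leads from a direction inside $P^c$ to one inside $P$. Hence $\nu(P^c\times P)$ is at least the smallest measure of a used turn.
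\end{proof}

\subsection{Very small trees}

\begin{facts}\label{facts}
Let $T$ be a minimal very small $H$-tree.

\smallskip\noindent
(1) \cite{GaL,Le,LL} There are finitely many conjugacy classes of point stabilizers, and these are finitely generated. An {\em edge} of $T$ is a maximal segment without branch points in its interior. Collapsing the complement of the open edges gives a cocompact simplicial tree $S(T)$. It is a point if and only if $T$ has dense orbits, and in that case $T$ has trivial arc stabilizers. A tree with trivial arc stabilizers has at most $3N$ orbits of edges.

\smallskip\noindent
(2) Assume that $T$ has trivial arc stabilizers, and let $\vol(T)$ be the total length of the edges of $T$ modulo $H$. It is the infimum of the volumes of the marked metric graphs whose universal cover has an equivariant 1-Lipschitz map to $T$, and it is upper semi-continuous in $T$ (see \cite{LL,AK}). Hence, by \cite[Lemma 3.1]{BFH97}, an equivariant 1-Lipschitz map $g$ from $T$ to a very small tree sends any segment $[x,y]$ into the closed $\vol(T)$-neighborhood of $[gx,gy]$.

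\smallskip\noindent
(3) \cite{CHL07,CHL08} If $T$ has dense orbits, then every orbit map $H\to T$ extends to the same equivariant map $Q:\partial H\to\overline T\cup\partial T$, continuously for the topology generated by the directions. A line $\ell=(\xi,\xi')$ belongs to $L^2(T)$ if and only if $Q(\xi)=Q(\xi')$. This point lies in the completion $\overline T$ and is denoted by $Q(\ell)$.

\smallskip\noindent
(4) \cite{CH} If $T$ has dense orbits, then only finitely many $H$-orbits of points $\xi$ satisfy both $\#Q^{-1}(Q(\xi))\geq3$ and $\xi\notin\partial\Stab(Q(\xi))$.
\end{facts}

\begin{rem}\label{dense}
Let $T$ have dense orbits.

\smallskip\noindent
(a) Only finitely many minimal sublaminations of $L^2(T)$ are not carried by point stabilizers. Indeed, such a lamination is not periodic, so it has two distinct leaves with a common terminal end $\xi$. This end determines the lamination, and Facts \ref{facts} (4) applies to it.

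\smallskip\noindent
(b) If a dual current gives positive measure to $\{\ell\mid Q(\ell)=x\}$, then by Poincar\'e recurrence along the leaves, almost every such $\ell$ is carried by $\Stab(x)$.
\end{rem}

\begin{lem}\label{stabilizers}
Let $T$ have dense orbits. If an atoroidal automorphism $\varphi$ of $H$ permutes the conjugacy classes of non-trivial point stabilizers of $T$, then these form a free factor system.
\end{lem}

\begin{proof}
Let $B$ be a factor of the smallest free factor system that carries them. Up to conjugacy it is preserved by a power of $\varphi$, and it is freely indecomposable relative to the point stabilizers it contains. Suppose that $B$ is not elliptic. Then it splits over $\Z$ relative to these subgroups \cite[Theorem 9.6]{BF95}. So its canonical relative JSJ decomposition \cite[\S9]{GL17} has an edge, or consists of a surface with boundary. The edge groups or the boundary curves give a $\varphi$-periodic conjugacy class, which is excluded. Thus $B$ is a point stabilizer.
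\end{proof}

\subsection{McCool groups}

For $\varphi\in\Out(\FN)$ set $\|\varphi\|=\max\{\|\varphi(w)\| : \|w\|\leq2\}$. Up to a bounded error, $\log\|\varphi\|$ is the Lipschitz distance by which $\varphi$ moves the standard rose. For a finite set $\cA\neq\emptyset$ of non-trivial conjugacy classes, $\Mc(\cA)\leq\Out(\FN)$ is the subgroup which fixes each of them. Note that $\Out(\FN)$ is virtually torsion-free, so that every infinite subgroup has an element of infinite order.

\begin{lem}\label{mccool}
Let $N\geq3$.
\begin{enumerate}
\item There is a bound $h=h(N)$ on the number of terms of a strictly decreasing chain of groups $\Mc(\cA)$.
\item If $\Mc(\cA)$ is finite, then there is $\varepsilon>0$ with $\max_{w\in\cA}\|\varphi(w)\|\geq\varepsilon\|\varphi\|$ for all $\varphi$.
\item If $\Mc(\cA)$ is infinite, then no atoroidal iwip normalizes it.
\end{enumerate}
\end{lem}

\begin{proof}
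Part (1) is the uniform chain condition of \cite{GL15}. If the inequality in (2) fails, then $\cA$ is elliptic in a very small limit tree, and thus \cite{Gu} in a very small simplicial tree. A twist of infinite order along one of its edges lies in $\Mc(\cA)$.

If an atoroidal iwip $\varphi$ normalizes $\Mc(\cA)$, then this group fixes all $\varphi^k(w)$ with $w\in\cA$. So it fixes the attracting and repelling currents $\mu_\pm$, which are their rescaled limits \cite{Uy14}. No tree is dual to $\mu_++\mu_-$ \cite{KL10}, so that the stabilizer of this current is finite.
\end{proof}

\subsection{The bundle of trees}\label{bundle}

Generate $E_\Gamma$ by a basis of $\FN$ and by lifts of the generators of $\Gamma$. In the Cayley graph, the fiber over $\gamma\in\Gamma$ is a Cayley tree $X_\gamma$ of $\FN$, with translation lengths $\|w\|_\gamma=\|\gamma^{-1}(w)\|$. Right multiplication gives equivariant bi-Lipschitz maps $f:X_\gamma\to X_\delta$ on the vertex sets, with constants depending only on $d(\gamma,\delta)$. Along a geodesic $(\gamma_j)$ of $\Gamma$ we write $X_j$, $\|w\|_j$ and $\|\nu\|_j=\langle X_j,\nu\rangle$. The realization of a line $\ell$ in $X_j$ is denoted by $\ell_j$.

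The extension {\em flares} if for every $k$ there are $\rho>1$, $n$ and $M$ such that any two $k$-Lipschitz lifts $(x_j),(y_j)$ of a geodesic $(\gamma_j)_{|j|\leq n}$ with $d_{X_0}(x_0,y_0)\geq M$ satisfy
$$\rho\, d_{X_0}(x_0,y_0)\leq\max_{j=\pm n}d_{X_j}(x_j,y_j).$$

\begin{thm}[{\cite[Theorem 4.3, Proposition 5.8]{MS}}]\label{MS}
If $E_\Gamma$ is hyperbolic, then it flares. If $\Gamma$ is hyperbolic and $E_\Gamma$ flares, then $E_\Gamma$ is hyperbolic.
\end{thm}

\section{Forcing}\label{forcing}

A {\em segment} is a non-degenerate oriented finite reduced edge path $u$ in one of the trees $X_\gamma$. Its length is $|u|$. The lines which run through $u$ form a product $u^-\times u^+$ of two disjoint clopen subsets of $\partial\FN$.

We write $u<v$ if some segment traverses first $u$ and then $v$, without a common edge, and we denote the shortest such segment by $[u,v]$. For edges, $e<e'$ is equivalent to $e^-\subsetneq e'^-$. Segments on a line always carry the orientation of the line, and ``disjoint'' means ``without common edge''.

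\begin{defn}
A segment $u\subset X_\gamma$ {\em forces} a segment $u'\subset X_\delta$ if $u^-\subset u'^-$ and $u^+\subset u'^+$. The edges of $X_\delta$ which are forced by $u$ form a segment $D_\delta u$, possibly empty. Along a geodesic we write $D_ju$.
\end{defn}

This is the part of the image of $u$ that survives every possible cancellation, a device familiar from train track theory. Forcing is transitive and $\FN$-equivariant.

\begin{lem}\label{rules}
There is an integer $L\geq6$ such that the following holds.
\begin{enumerate}
\item If $u<v$ force $u',v'\subset X_\delta$ respectively, then $u'<v'$.
\item If $a<u<b$, and $a,b$ force $a',b'\subset X_\delta$ respectively, then $[a',b']$ forces $u$.
\item If $u<wu$, and $u$ forces the edge $e\subset X_\delta$, then $[u,wu]$ forces the segment $[e,we]$, which has length $\|w\|_\delta+1$.
\item If $r$ consecutive periods of the axis of $w$ in $X_\gamma$ contain $q$ disjoint segments, each forcing at least $p$ edges of $X_\delta$, then $pq\leq r\|w\|_\delta$.
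\item The difference between $|D_\delta[x,y]|$ and $d(fx,fy)$ is bounded in terms of $d(\gamma,\delta)$.
\item If $d(\gamma,\delta)\leq k$, then every segment of length $\geq L^k$ in $X_\gamma$ forces an edge of $X_\delta$, and $\|w\|_\delta\leq L^k\|w\|_\gamma$ for all $w$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $e,e'$ be the last edges of $u,u'$. Then $e'^-\subset e^-\subsetneq v^-\subset v'^-$. In the same way, in (2) one has $a'^-\subset u^-$ and $b'^+\subset u^+$. Parts (3) and (4) follow from (1), since an edge $e$ with $e<we$ lies on the axis of $w$. Part (5) is bounded cancellation \cite{Co}. It gives (6) for $k=1$, and the general case follows from (1) by induction.
\end{proof}

From now on, up to the end of subsection \ref{sec-step7}, every statement about $\Gamma$ is made under the following assumption.

\begin{hyp}\label{hyp}
The group $\Gamma$ is infinite, and for some $c\in(0,1]$ one of the following holds:
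\begin{itemize}
\item[(A)] Every $w\neq1$ satisfies $\|\gamma(w)\|\geq L^{c|\gamma|}$ for all but finitely many $\gamma\in\Gamma$.
\item[(B)] All elements of infinite order in $\Gamma$ are atoroidal iwips, and $\|\gamma\|\geq L^{2c|\gamma|}$ for all but finitely many $\gamma\in\Gamma$.
\end{itemize}
\end{hyp}

Case (A) is the condition of Theorem \ref{main1}, and case (B) is condition (3) of Theorem \ref{main2}. In both cases the non-trivial conjugacy classes have finite stabilizers in $\Gamma$. Thus:
\begin{equation}\label{proper}
\text{for } w\neq1,\ d(\gamma,\delta)\text{ is bounded in terms of }\|w\|_\gamma\text{ and }\|w\|_\delta .
\end{equation}

\section{Steps 1 and 2}\label{steps12}

Throughout this section $(\gamma_j)$ is a geodesic of $\Gamma$, finite or not. All statements refer to times $j$ at which it is defined, and no constant depends on the geodesic.

The idea of Step 1 is as follows. If many disjoint segments survive until time $m$, then at some early time two of them are short, close to each other, and translates of one another. The translating element is short, so that it is very long at time $m$. Hence the segment spanned by the two survives well beyond time $m$.

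Fix a segment $v\subset X_0$ and a line $\ell$ through it. Let $N_m(t)$ be the maximal number of disjoint segments of $\ell_t$ each of which forces an edge of $D_mv$. Lemma \ref{rules} (1) gives $N_m(0)\leq|v|$, and $N_m(m)=|D_mv|$. If $D_mv\neq\emptyset$, then $N_m(t)\geq 1$ for all $t$.

\begin{lem}\label{long}
Assume $D_mv\neq\emptyset$. Among any disjoint segments of $\ell_t$ which force edges of $D_mv$, at most $5N_m(t')$ have length $\geq L^{|t-t'|}$. In particular, $N_m(t)\leq L^2N_m(t\pm1)$.
\end{lem}

\begin{proof}
Group the long segments into consecutive triples $a<u<b$. The outer two force edges $a',b'$ of $\ell_{t'}$. By Lemma \ref{rules} the segments $[a',b']$ are disjoint, and each forces the corresponding $u$. So there are at most $3N_m(t')+2$ long segments. For the last claim, apply this to the segments spanned by blocks of $L$ consecutive members of a maximal family.
\end{proof}

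\begin{prop}[Step 1]\label{step1}
Let $\theta\in(0,1]$, and let $n$ be sufficiently large in terms of $\theta$. Let $0\leq t_0\leq n$ and $m\geq t_0+\theta n$, and assume that $N_m(t)\geq L^{\theta n}|v|$ for some $t\in[0,t_0]$.

Then for some $t'\in[0,t_0]$ there are at least $L^{\theta n/4}|v|$ disjoint segments of $\ell_{t'}$, each of which forces a subsegment of $D_mv$ of length at least $L^{c(m-t_0)}$.
\end{prop}

\begin{proof}
Set $b(t)=\log_L(N_m(t)/|v|)-\theta t/4$. Call $t\in[0,t_0]$ a {\em record} if $b(t)\geq\theta n/2$ and $b(t)\geq b(t')$ for all $t'\in[0,t]$, as in Pliss' lemma. The function $b$ has $b(0)\leq0$, has increments at most 2, and reaches $3\theta n/4$. So there are at least $\theta n/8$ records, and each of them is at least $\theta n/4$. For a record $t$ and any $s\leq t$, Lemma \ref{long} gives:
\begin{itemize}
\item[$(*)$] Among any disjoint segments of $\ell_t$ which force edges of $D_mv$, at most $5L^{-\theta s/4}N_m(t)$ have length $\geq L^s$.
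\end{itemize}

For a non-trivial conjugacy class $\alpha$, let $F(\alpha)$ be the maximum, over $t'\in[0,t_0]$, of the number of disjoint segments of $\ell_{t'}$ each of which forces some segment $[e,we]\subset D_mv$ with $w\in\alpha$. Define
$$\cA(t,K)=\{\alpha\ :\ \|\alpha\|_t\leq K,\ \ F(\alpha)\geq N_m(t)/K\}.$$

\smallskip\noindent
{\em Claim: there is $K_0=K_0(\theta)$ with $\cA(t,K_0)\neq\emptyset$ for every record $t$.}

Take a family which realizes $N_m(t)$, and discard its last member. By $(*)$, for some $s_1=s_1(\theta)$ at least $N_m(t)/2$ of the remaining segments have length less than $L^{s_1}$. They lie in at most $Z=Z(s_1)$ orbits under $\FN$. Group them into consecutive blocks of $Z+1$. By $(*)$ again, for some $s_2=s_2(\theta)$ at least $N_m(t)/(8Z+8)$ of the blocks span a segment of length less than $L^{s_2}$.

Each such block contains two members $u<wu$, and $\|w\|_t\leq L^{s_2}$. Let $e\subset D_mv$ be an edge forced by $u$. Then $[u,wu]$ forces $[e,we]$. This segment lies in $D_mv$, because $we$ precedes the edges forced by the discarded member. The number of possible conjugacy classes for $w$ is bounded, and the claim follows.

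\smallskip

It now suffices to find a record $t$, a number $K$ bounded in terms of $\theta$, and a class $\alpha\in\cA(t,K)$ with $\|\alpha\|_m\geq L^{c(m-t)}$. Indeed, for large $n$ one then has $F(\alpha)\geq L^{\theta n/2}|v|/K\geq L^{\theta n/4}|v|$.

Note that $m-t\geq\theta n$ is large, and that only finitely many conjugacy classes have length at most $K$. So in case (A) any $\alpha\in\cA(t,K_0)$ will do. In case (B), by Lemma \ref{mccool} (2), it suffices to find $t$ and $K$ such that $M(t,K):=\Mc(\cA(t,K))$ is finite.

For this we define $K_1\leq\dots\leq K_h$ inductively, with $h$ from Lemma \ref{mccool} (1). By part (3) of that lemma, only finitely many elements of $\Gamma$ conjugate one infinite McCool group to a given other one. So there is $r_i$, depending only on $K_i$, such that $M(t,K_i)$ and $M(t',K_i)$ cannot be equal and infinite if $|t-t'|\geq r_i$. Choose $r_i'$ so that, for large $n$, any set of at least $\theta n/(8h)$ integers in $[0,n]$ has two elements whose distance lies in $[r_i,r_i']$. By Lemmas \ref{rules} (6) and \ref{long} there is $K_{i+1}$ with
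$$\cA(t,K_i)\subset\cA(t',K_{i+1})\quad\text{whenever }|t-t'|\leq r_i'.$$

Suppose that $M(t,K_h)$ is infinite for all records $t$. Each record has an index $i<h$ with $M(t,K_i)=M(t,K_{i+1})$. Two records $t,t'$ with $|t-t'|\in[r_i,r_i']$ share such an index $i$. Then
$$M(t,K_i)\supset M(t',K_{i+1})=M(t',K_i),$$
and by symmetry equality holds. This contradicts the choice of $r_i$.
\end{proof}

\begin{prop}[Step 2]\label{step2}
For every $\theta\in(0,c/2]$ there is an integer $n(\theta)\geq1$ with the following property. If a segment $v\subset X_0$ satisfies $|D_nv|\geq L^{\theta n}|v|$ for some $n\geq n(\theta)$, then
$$|D_jv|\geq L^{cj/2}|v|\quad\text{for all }j\geq2n .$$
\end{prop}

\begin{proof}
Set $t_0=n-\lfloor\theta n/4\rfloor$. By Lemma \ref{long} we have $N_n(t_0)\geq L^{\theta n/2}|v|$. Let $j\in[2n,4n]$. For some $k=k(\theta)$ and all large $n$ there are integers $n=m_0\leq\dots\leq m_k=j$ with $m_{i+1}-m_i\leq c(m_i-t_0)$. By Lemma \ref{rules} (6), a subsegment of $D_{m_i}v$ of length at least $L^{c(m_i-t_0)}$ forces an edge of $D_{m_{i+1}}v$.

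Thus we can apply Proposition \ref{step1} successively for $i=0,\dots,k$, with $m=m_i$ and with $4^{-i}\theta/8$ in place of $\theta$. The last application gives at least $|v|$ disjoint subsegments of $D_jv$, each of length at least $L^{c(j-t_0)}\geq L^{cj/2}$.

This proves the claim for $j\leq4n$. In particular the hypothesis holds again with $2n$ in place of $n$, and we iterate.
\end{proof}

Let $\Omega$ be the compact space of biinfinite geodesics $\omega=(\gamma_j)_{j\in\Z}$ with $\gamma_0=1$, and let $\sigma\omega=(\gamma_1^{-1}\gamma_{j+1})_{j\in\Z}$. If $y$ is a line, a tree or any other object on which $\Gamma$ acts, we set $\sigma(\omega,y)=(\sigma\omega,\gamma_1^{-1}y)$. Lines and subgroups are taken here up to the action of $\FN$.

\begin{defn}
A segment $v\subset X_i$ is a {\em forward seed}, at time $i$ and of duration $n$, if $|D_{i+n}v|\geq L^{\theta n}|v|$ for some $\theta\in(0,c/2]$ with $n\geq n(\theta)$. For $\omega\in\Omega$, the {\em slow lamination} $\Lambda^+(\omega)$ consists of the lines $\ell$ such that no $\ell_i$ with $i\in\Z$ contains a forward seed. By reversing time one defines {\em backward seeds} and $\Lambda^-(\omega)$.
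\end{defn}

Containing a seed is an open condition. Hence the two sets $\{(\omega,\ell)\mid\ell\in\Lambda^\pm(\omega)\}$ are closed and $\sigma$-invariant.

\begin{lem}\label{slow}
(a) A current $\nu$ supported in $\Lambda^+(\omega)$ satisfies $\|\nu\|_n\leq L^{\theta n}\|\nu\|_0$ for all $\theta\in(0,c/2]$ and $n\geq n(\theta)$. The symmetric statement holds for $\Lambda^-(\omega)$.

\noindent
(b) In case (A), no $w\neq1$ closes a diagonal chain in $\Lambda^+(\omega)$.
\end{lem}

\begin{proof}
Let $\ell\in\Lambda^+(\omega)$ and $n\geq n(\theta)$. By Lemma \ref{rules} (5), the map $f:X_i\to X_{i+n}$ satisfies
\begin{equation}\label{slow-ineq}
d(fx,fy)\leq L^{\theta n}d(x,y)+B_n\quad\text{for all vertices }x,y\in\ell_i,
\end{equation}
where $B_n$ depends only on $n$. Averaging over long segments gives (a).

For (b), take a shortest chain closed by $w$, and extend it by $\xi_{p+k}=w\xi_p$. If $w$ fixes some $\xi_p$, then the axis of $w$ is a limit of leaves, and (a) applied to $\eta_w$ contradicts (A).

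Otherwise $\xi_{p-1},\xi_p,\xi_{p+1}$ are distinct for all $p$. Let $z^p_i$ be their center in $X_i$. The points $z_i^{p-1}$ and $z_i^p$ lie on a common leaf, and $f(z^p_i)$ lies within a distance of $z^p_{i+n}$ which depends only on $n$. By iterating \eqref{slow-ineq} we see that
$$\|w\|_i\leq\sum_{p=1}^kd(z_i^{p-1},z_i^p)$$
has exponential growth rate at most $L^\theta$. This again contradicts (A).
\end{proof}

\section{Steps 3 and 4}\label{steps34}

In this section $H$ is again a non-abelian free group of rank at most $N$. Step 3 is our version of the loss of illegal turns in \cite[\S4]{KL14}. The role of the periodic Nielsen paths is played by a countable set of points in the tree.

\begin{prop}[Step 3]\label{step3}
Let $T$ be a very small $H$-tree with dense orbits, whose non-trivial point stabilizers form a free factor system. Let $\nu\neq0$ be a dual current which gives measure $0$ to every set $\{\ell\mid Q(\ell)=x\}$. Let $a\in H$ be elliptic in $T$, possibly trivial. Then $\supp(\nu+\eta_a)$ is unfoldable.
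\end{prop}

\begin{proof}
Choose a simplicial metric tree $S_0$, with trivial edge stabilizers and the same elliptic subgroups as $T$, and an equivariant map $S_0\to T$ which is isometric on edges. After tightening this map and collapsing edges of length $0$, there are at least two gates at every vertex. The canonical folding construction \cite[\S3]{GL07} gives a continuous path of trees $S_t$ from $S_0$ to $T$, with factorizations $S_0\to S_t\to T$ by morphisms. The trees $S_t$ are minimal and have trivial arc stabilizers.

If $\vol(S_t)=0$, then by Facts \ref{facts} (2) the morphism $S_t\to T$ does not fold, so that it is an isometry. Let $t$ increase to the first time at which the path reaches $T$. By upper semi-continuity we obtain factorizations
$$S_0\to T_k\overset{g_k}{\longrightarrow}T\quad\text{with}\quad 0<v_k:=\vol(T_k)\to0 .$$
Let $y_k$ be the midpoint of a longest edge of $T_k$. Distinct translates of $y_k$ have distance at least $v_k/3N$.

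Fix a Cayley tree $X$ of $H$ and an equivariant map $X\to S_0$ which is linear on edges. Denote by $q_k:X\to T_k$ the composition; the map $g_kq_k$ does not depend on $k$. We say that a line $\ell$, with vertices $(x_i)_{i\in\Z}$ in $X$, {\em crosses} a point $y\in T_k$ if $y\in[q_kx_{-i},q_kx_i]$ for all large $i$. By Facts \ref{facts} (2) and (3), if $\ell\in L^2(T)$ crosses $y$, then
\begin{equation}\label{near}
d(g_ky,Q(\ell))\leq v_k .
\end{equation}
Since $q_k^{-1}(y_k)$ is bounded, the point $y_k$ divides $\partial H$ into two non-empty clopen sets $P_k$ and $P_k^c$. As $a$ is elliptic in $T_k$, we have $\eta_a(P_k^c\times P_k)=0$. By Lemma \ref{whitehead} it remains to show that $\nu(P_k^c\times P_k)\to0$ along a subsequence.

\smallskip

Let $\beta=[x,x']$ be a segment of $X$, and set $\beta_k=[q_kx,q_kx']$. This is a concatenation of pieces on which $g_k$ is isometric, and their number is bounded independently of $k$. The images in $T$ of the concatenation points lie in a compact set independent of $k$. By passing to a subsequence we can assume that they converge, for every $\beta$. The limits form a countable set $C\subset T$.

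For a leaf $\ell$ through $\beta$, let $n_k(\beta,\ell)$ be the number of translates of $y_k$ which lie on $\beta_k$ and are crossed by $\ell$. By \eqref{near}, each piece contains at most $6N+1$ of them. So $n_k(\beta,\ell)$ is bounded in terms of $\beta$.

If $Q(\ell)\notin C$, then by \eqref{near}, for large $k$ the leaf $\ell$ crosses no concatenation point of $\beta_k$. The set of crossed points is convex, so that it then meets at most one piece. Thus $\limsup_kn_k(\beta,\ell)\leq6N+1$ for $\nu$-almost every $\ell$.

There are $r$ ways to subdivide a line into segments $\beta$ of length $r$, and for each of them the $\beta_k$ cover all crossed points. By the $H$-invariance of $\nu$ this gives
$$r\,\nu(P_k^c\times P_k)\leq\sum_\beta\int_{\ell\supset\beta}n_k(\beta,\ell)\,d\nu(\ell),$$
where $\beta$ runs over representatives of the orbits of segments of length $r$. The total mass $m=\sum_\beta\nu\{\ell\supset\beta\}$ does not depend on $r$. Fatou's lemma yields $\limsup_k\nu(P_k^c\times P_k)\leq(6N+1)m/r$, and $r$ is arbitrary.
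\end{proof}

Step 4 follows the blow-up argument of \cite[\S6]{KL14}, with limits of long edges in place of eigenrays. Unfolding sequences were used to study dual laminations in \cite{CH,CHR}.

\begin{prop}[Step 4]\label{step4}
Let $\Lambda$ be a minimal lamination which fills $H$, and in which no $w\neq1$ closes a diagonal chain. Let $M\supset\Lambda$ be an unfoldable lamination. Then every current supported in $M$ is supported in $\Lambda$.
\end{prop}

\begin{proof}
Since $\Lambda$ fills, in every marked graph it crosses all edges and has connected Whitehead graphs. Hence in every marked graph $\tau$ some Whitehead graph of $M$ has a cut vertex $e$. The other germs at the initial vertex of $e$ then fall into two non-empty classes, with no turn of $M$ between them. Split this vertex into two, one for each class, and give each its own copy of $e$. The resulting marked graph has one more edge, it folds onto $\tau$, and all leaves of $M$ lift to it.

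Starting from a rose, we obtain marked graphs $\tau_k$ whose number of edges tends to infinity. Their edges are labeled by generators of $H$, and the leaves of $M$ read reduced words in $\tau_k$. Call an {\em arc} of $\tau_k$ a maximal edge path whose interior vertices have valence 2. There are at most $3N$ arcs, and each of them reads a subword of a leaf of $\Lambda$.

After passing to a subsequence, the $\tau_k$ all have the same topological type, and each arc is either {\em short}, with a label independent of $k$, or {\em long}, with length tending to infinity. The vertices of valence $\geq3$ together with the short arcs form a labeled proper subgraph $Y$, which does not depend on $k$. We claim that $Y$ is a forest.

\smallskip

Suppose that a component $Y_0$ contains a circle. Its labels determine a non-trivial proper free factor of $H$, which carries no leaf of $\Lambda$. Hence there is a bound, independent of $k$, on the length of the subpaths of leaves of $\Lambda$ inside $Y_0$. Each passage of $\Lambda$ through $Y_0$ is given by a triple $(g,p,g')$, where $g,g'$ are germs of long arcs issuing from $Y_0$ and $p$ is a path in $Y_0$.

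We pass to a further subsequence, so that the finite set of passages does not depend on $k$, and so that the word read along the long arc from any germ $g$ converges to an infinite word $\rho_g$. For every passage, $\rho_g^{-1}\,p\,\rho_{g'}$ is then a leaf of $\Lambda$.

Let $W$ be the graph which has the germs as vertices and the passages as edges. It maps naturally to $Y_0$. If a loop in $W$ maps to $w\in\pi_1(Y_0)\leq H$, then the leaves $\rho_g^{-1}p\rho_{g'}$ along this loop form a diagonal chain closed by $w$. So $w=1$.

Thus $W\to Y_0$ is null-homotopic. We can therefore slide the attaching points of the long arcs within $Y_0$ until all passages are trivial. In the resulting marked graph $\Lambda$ crosses no edge of $Y_0$. This is impossible as $\Lambda$ fills, and the claim is proved.

\smallskip

It follows that, for every $r$, each leaf of $M$ is a concatenation of subwords of $\Lambda$ of length at least $r$, separated by words whose length is bounded independently of $r$. A word which does not occur in $\Lambda$ has therefore frequency $0$ on all leaves of $M$.
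\end{proof}

\section{Steps 5--7}\label{steps57}

\subsection{The slow laminations are disjoint}

We use Poincar\'e recurrence in the following form. Consider a $\sigma$-invariant probability measure on pairs $(\omega,y)$, where $y$ lies in a countable $\Gamma$-set. Then almost surely $\gamma_ny=y$ for infinitely many $n>0$. In particular $y$ is fixed by an element of infinite order in $\Gamma$, and any such element is atoroidal.

\begin{prop}[Step 5]\label{step5}
Let $\cK$ be a non-empty closed $\sigma$-invariant set of pairs $(\omega,\ell)$, whose non-empty fibers $\cK_\omega$ are sublaminations of $\Lambda^+(\omega)$. Then there is an ergodic $\sigma$-invariant probability measure on pairs $(\omega,H)$, with $H$ a non-abelian free factor of $\FN$, such that almost surely the following holds. There is a minimal lamination $\Lambda\subset\cK_\omega$ of $H$ such that:
\begin{enumerate}
\item $\Lambda$ fills $H$, and no $w\in H\smallsetminus\{1\}$ closes a diagonal chain in $\Lambda$.
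\item Every current of $H$ which is supported in $\Lambda^+(\omega)$ is supported in $\Lambda$.
\end{enumerate}
If all elements of infinite order in $\Gamma$ are iwips, then $H=\FN$.
\end{prop}

\begin{proof}
Consider ergodic invariant probability measures on pairs $(\omega,H)$ such that the free factor $H$ carries a leaf of $\cK_\omega$. They exist with $H=\FN$, since $\cK$ projects to a compact invariant subset of $\Omega$. Choose one for which the rank of $H$ is minimal. By recurrence $H$ is not cyclic, and the last assertion holds. Minimality of the rank has the following consequence:
\begin{itemize}
\item[$(**)$] Suppose that a finite set of conjugacy classes of proper free factors of $H$ is assigned measurably and equivariantly, possibly after extending the measure invariantly by further coordinates. Then almost surely none of them carries a leaf of $\cK_\omega$.
\end{itemize}
Otherwise we could choose uniformly at random among those which do, and pass to an ergodic component.

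\smallskip

Let $\lambda_n$ be the supremum of $\|w\|_n/\|w\|_0$ over $w\in H\smallsetminus\{1\}$. By Hypothesis \ref{hyp} it has exponential growth rate at least $L^c$; recall that $H=\FN$ in case (B). The minimal $H$-subtrees of the $X_n$, rescaled by $1/\lambda_n$, subconverge to a very small $H$-tree. By Lemma \ref{slow} (a), this tree is dual to every current of $H$ supported in $\Lambda^+(\omega)$.

The projective classes of $H$-trees $T$ with this duality property thus form a non-empty compact set, which depends measurably and equivariantly on $(\omega,H)$. By the Krylov--Bogolyubov theorem for random compact sets \cite[\S1.6]{Ar}, our measure extends to an invariant measure on such triples $(\omega,H,T)$.

By recurrence, almost surely an atoroidal element preserves $H$, as well as the finite sets of conjugacy classes of point stabilizers of $T$ and of edge stabilizers of $S(T)$. So the latter are trivial. If $S(T)$ were not a point, then every current dual to $T$ would be dual to this free splitting. Its support would be carried by the vertex groups, contrary to $(**)$. Hence $T$ has dense orbits.

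By Lemma \ref{stabilizers} the point stabilizers of $T$ form a free factor system, and by $(**)$ they carry no leaf of $\cK_\omega$. All minimal laminations of $H$ in $\cK_\omega$ support currents, so they lie in $L^2(T)$. By Remark \ref{dense} (a) they are finite in number. Applying $(**)$ to the smallest free factors which carry them, we see that they all fill $H$. Let $\Lambda$ be one of them.

In case (A), statement (1) now follows from Lemma \ref{slow} (b). In case (B) no element of infinite order preserves a non-trivial proper free factor system, so that the action on $T$, and hence on $\overline T$, is free. An element which closes a diagonal chain fixes the point $Q(\xi_0)\in\overline T$, so it is trivial.

\smallskip

Let $\mu$ be a current with support $\Lambda$. By Remark \ref{dense} (b), Proposition \ref{step3} applies to $\mu$. If some $a\neq1$ were elliptic in $T$, then by Propositions \ref{step3} and \ref{step4} its axis would be a leaf of $\Lambda$ carried by a point stabilizer. So the action on $T$ is free in both cases.

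Now let $\nu$ be a current as in (2). It is dual to $T$, and by Remark \ref{dense} (b) we can apply Proposition \ref{step3} to $\mu+\nu$. Proposition \ref{step4} shows that $\nu$ is supported in $\Lambda$.
\end{proof}

\begin{prop}[Step 6]\label{step6}
For every $\omega\in\Omega$ one has $\Lambda^+(\omega)\cap\Lambda^-(\omega)=\emptyset$.
\end{prop}

\begin{proof}
Otherwise we apply Proposition \ref{step5} with $\cK_\omega=\Lambda^+(\omega)\cap\Lambda^-(\omega)$. Set $\theta=c/4$ and $p=n(\theta)$. Almost surely, every current $\nu$ of $H$ supported in $\Lambda^+(\omega)$ is also supported in $\Lambda^-(\omega)$, so that $\|\nu\|_{-p}\leq L^{\theta p}\|\nu\|_0$.

Let $\Theta_k(\omega,H)\in[0,p]$ be the supremum of $0$ and of the numbers $\log_L(\|w\|_{-p}/\|w\|_0)$. Here $w$ runs over the non-trivial elements of $H$ whose axis contains no forward seed of duration at most $k$ at a time in $[-k,k]$. These functions decrease with $k$. By compactness of the space of projectivized currents of $H$, their limit is almost surely at most $\theta p$. Fix $k$ with $\int\Theta_k\leq2\theta p$.

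Take $(\omega,H)$ generic for recurrence and for the ergodic theorem, and consider large $n$ with $\gamma_nH=H$. Fix $w\in H\smallsetminus\{1\}$, and let $w_n\in H$ represent $\gamma_n(w)$, so that $\|w_n\|_n=\|w\|$. By Lemma \ref{rules} (4), any segment $v$ on an axis of $w_n$ satisfies $|D_nv|\leq|v|\,\|w\|$. By Proposition \ref{step2}, the axis of $w_n$ therefore contains no forward seed of duration at most $k$ before the time $n-n_0$, where $n_0$ depends only on $k$ and $w$. Hence
$$\log_L\frac{\|w_n\|_{j-p}}{\|w_n\|_j}\leq\Theta_k(\sigma^j(\omega,H))\quad\text{for all }j<n-n_0-k .$$

We sum over $j\geq0$ in that residue class modulo $p$ for which the right-hand side has the smallest sum. The ergodic theorem gives
$$\|\gamma_n(w)\|=\|w_n\|_0\leq L^{3\theta n}$$
for all large such $n$. As $|\gamma_n|=n$, this contradicts (A). In case (B) we have $H=\FN$, and we apply the estimate to the finitely many classes $w$ of length at most 2.
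\end{proof}

\subsection{Hyperbolicity}\label{sec-step7}

\begin{cor}\label{dichotomy}
There is an integer $R\geq1$ with the following property. For every geodesic $(\gamma_j)$ which is defined at least for $|j|\leq R$, every segment $u\subset X_0$ of length $R$ satisfies
$$|D_ju|\geq L^{c|j|/3}$$
for all $j\geq R$ or for all $j\leq-R$. We call $u$ of {\em forward} or of {\em backward type} accordingly.
\end{cor}

\begin{proof}
If $\ell_i$ contains a seed, then a sufficiently long segment of $\ell_0$ around any given vertex forces it. By Proposition \ref{step6} and compactness, there is therefore an $R$ such that every $u$ as above forces a forward or a backward seed, at a time $i$ and of a duration $n$ with $|i|,n\leq R/3$. Now apply Proposition \ref{step2}.
\end{proof}

\begin{prop}[Step 7]\label{step7}
The groups $\Gamma$ and $E_\Gamma$ are word-hyperbolic.
\end{prop}

\begin{proof}
A segment $v\subset X_0$ contains $\lfloor|v|/R\rfloor$ disjoint segments of length $R$, and at least half of them have the same type. So for a suitable $n$, every $v$ with $|v|\geq R$ satisfies $\max(|D_nv|,|D_{-n}v|)\geq3|v|$. For a $k$-Lipschitz lift $(x_j)$, the distance from $x_{\pm n}$ to $f(x_0)$ is bounded in terms of $k$ and $n$. By Lemma \ref{rules} (5) the extension flares. In view of Theorem \ref{MS}, it remains to show that $\Gamma$ is hyperbolic.

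\smallskip

By Papasoglu's theorem \cite{Pa}, it suffices to show that the geodesic bigons in the Cayley graph of $\Gamma$ are uniformly thin. We first fix three constants:
\begin{itemize}
\item $K$, such that every segment of length $K$ contains subsegments $u<au$ with $|u|=R$ and $a\in\FN$;
\item $s\geq R$, such that $L^{cs/3}\geq K$;
\item $D$, such that $\|a\|_\delta\geq L^{3s}$ whenever $a\neq1$, $\|a\|_\gamma\leq K$ and $d(\gamma,\delta)\geq D$. It exists by \eqref{proper}.
\end{itemize}
Number the vertices on both sides of a bigon, starting from its initial point (which need not be a vertex). Consider a maximal interval of indices on which corresponding vertices have distance at least $2D+2$. It gives geodesics $(\gamma_j)_{0\leq j\leq n}$ and $(\gamma'_j)_{0\leq j\leq n}$ with
$$d(\gamma_0,\gamma_0'),\ d(\gamma_n,\gamma_n')\leq2D+4,$$
and with
$$d(\gamma_j,\gamma'_m)\geq\max(|j-m|-2,\ 2D+2-|j-m|)\geq D$$
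for all $j,m$. We have to bound $n$.

Let $w$ satisfy $\|w\|_0=1$, and let $\ell$ be its axis. By Lemma \ref{rules} (4), a segment of length $R$ on $\ell_j$ forces at most $R$ edges of $X_0$. So there is a constant $R'$ such that for $R'\leq j\leq n-R$ all these segments are of forward type.

Let $P(j,m)$ be the statement that every segment of length $R$ on $\ell_j$ forces an edge of $X_{\gamma'_m}$. Choose $n_1\geq R$ with $cn_1/3\geq2D+4$. For large $n$, Lemma \ref{rules} (6) gives $P(n-n_1,n)$. We claim that
$$P(j,m)\ \Longrightarrow\ P(j-s,m-3s),$$
as long as $R'+s\leq j\leq n$ and $m\geq3s$. Indeed, a segment of length $R$ on $\ell_{j-s}$ forces a segment of length $K$ on $\ell_j$. The latter contains some $u<au$ with $|u|=R$ and $\|a\|_j\leq K$. By $P(j,m)$ and Lemma \ref{rules} (3), it forces a segment of $X_{\gamma'_m}$ of length at least $\|a\|_{\gamma_m'}\geq L^{3s}$. This in turn forces an edge of $X_{\gamma'_{m-3s}}$.

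For large $n$ we thus obtain $P(j,m)$ for some $m<3s$ and $j\geq2n/3-n_1$. Lemma \ref{rules} (4) and (6) give
$$\|w\|_j\leq R\,\|w\|_{\gamma'_m}\leq R\,L^{2D+4+3s}.$$
By \eqref{proper} this bounds $j$, and hence $n$.
\end{proof}

\subsection{Conclusion}

Both theorems are trivial for finite $\Gamma$, so we assume that $\Gamma$ is infinite.

\begin{proof}[Proof of Theorem \ref{main1}]
The condition is sufficient by case (A) of Proposition \ref{step7}.

Conversely, let $E_\Gamma$ be hyperbolic, so that it flares. By bounded cancellation there is a constant $k$ such that, for any $w\neq1$, any geodesic has a $k$-Lipschitz lift $(x_j)$ along the axes of $w$. We apply flaring to $(x_j)$ and $(w^qx_j)$, with $q$ large. This gives $\rho>1$ and $n$, independent of $w$ and of the geodesic, such that the numbers $a_i=\|w\|_{in}$ satisfy
$$\rho\,a_i\leq\max(a_{i-1},a_{i+1}).$$
Such a sequence of positive integers decreases during at most $1+\log_\rho a_0$ initial steps. After one more step it increases by a factor of at least $\rho$ at every step. Hence any $\lambda\in(1,\rho^{1/n})$ has the required property.
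\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We have noted that $(2)\Rightarrow(3)$, and $(3)\Rightarrow(1)$ is case (B) of Proposition \ref{step7}. Assume (1). By Theorem \ref{main1}, we are then in case (A) of Hypothesis \ref{hyp}. Call $\gamma\in\Gamma$ a {\em center} of $w\neq1$ if it minimizes $\|w\|_\gamma$.

\smallskip\noindent
{\em Claim: there is a constant $D$ such that, if $w$ and $w'$ lie in a common proper free factor, then any center of $w$ is within distance $D$ of any center of $w'$.}

Otherwise there are such pairs $w_i,w_i'$, and longer and longer geodesics from a center of $w'_i$ to a center of $w_i$. Translate their midpoints to $1$. After passing to a subsequence, the geodesics converge to some $\omega\in\Omega$, and the currents $\eta_{w_i}/\|w_i\|$ and $\eta_{w'_i}/\|w'_i\|$ converge to currents $\nu$ and $\nu'$.

Suppose that a leaf of $\supp(\nu)$ contains a forward seed. Then disjoint translates of this seed, in one of its orientations, occur on the axes of the $w_i$ with a frequency bounded away from $0$. By Proposition \ref{step2} and Lemma \ref{rules} (4), for large $i$ the length of $w_i$ at the end of its geodesic would exceed $\|w_i\|_0$. This is impossible at a center. So $\supp(\nu)\subset\Lambda^+(\omega)$, and similarly $\supp(\nu')\subset\Lambda^-(\omega)$.

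The lamination $\supp(\eta_{w_i}+\eta_{w'_i})$ is unfoldable by Lemma \ref{whitehead}. This property passes to sublaminations and to limits, because a Whitehead graph stays connected and without cut vertex when turns are added. Let $\Omega'$ be the set of $\omega\in\Omega$ for which some unfoldable lamination meets both $\Lambda^+(\omega)$ and $\Lambda^-(\omega)$. It follows that $\Omega'$ is non-empty, closed and $\sigma$-invariant.

Apply Proposition \ref{step5} to the set of pairs $(\omega,\ell)$ with $\omega\in\Omega'$ and $\ell\in\Lambda^+(\omega)$. We obtain $H=\FN$, some $\omega\in\Omega'$, and a lamination $\Lambda$ which satisfies the hypotheses of Proposition \ref{step4} and is the only minimal sublamination of $\Lambda^+(\omega)$. Let $M$ be an unfoldable lamination which meets both slow laminations. Then $M\supset\Lambda$. By Proposition \ref{step4}, a non-zero current supported in $M\cap\Lambda^-(\omega)$ is supported in $\Lambda\subset\Lambda^+(\omega)$. This contradicts Proposition \ref{step6}, and the claim is proved.

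\smallskip

Assign to each vertex of $\FF$ a center of one of its non-trivial elements. By the claim, this map sends adjacent vertices to points at distance at most $D$, and it is $\Gamma$-equivariant up to an error of $D$. So it is a coarsely Lipschitz coarse left inverse of the orbit map, and the latter is a quasi-isometric embedding. (This last step is in the spirit of the width argument of \cite{DT2}.)
\end{proof}

\section{Discussion}\label{discussion}

\begin{rem}
Both assumptions on the elements of $\Gamma$ in Theorem \ref{main2} are needed. The cyclic group generated by a reducible atoroidal automorphism satisfies (1) and (3), but not (2). The cyclic group generated by an iwip which comes from a surface satisfies (2) and (3), but not (1).
\end{rem}

\begin{rem}
Theorem \ref{main1} applies to arbitrary extensions $1\to\FN\to E\to G\to1$ with $G$ finitely generated. The kernel of $G\to\Out(\FN)$ is isomorphic to the centralizer of $\FN$ in $E$. It is finite if $E$ is hyperbolic, and also if $G$ satisfies the growth condition. In either case $E$ is a finite extension of $E_\Gamma$, where $\Gamma$ is the image of $G$.
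\end{rem}

Two questions are not settled by our arguments.

\smallskip

{\em Does Theorem \ref{main1} remain true if $\lambda$ is allowed to depend on $w$?} In Step 2 the number of applications of Step 1 depends on the growth rate, while the lengths of the conjugacy classes which occur depend on that number. This is why we need a common rate.

\smallskip

{\em Can Outer space be replaced, in condition (3) of Theorem \ref{main2}, by $\Out(\FN)$ with a word metric?} This would be the literal analogue of \cite{BBKL}. By Theorem \ref{main2}, it amounts to showing that $\log\|\gamma\|$ is comparable to $|\gamma|$ on every undistorted subgroup whose elements of infinite order are atoroidal iwips.

\end{document}
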